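\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\calK}{{\cal K}}
\newcommand{\calU}{{\cal U}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\qed}{\ $\dashv$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\title{Support sets under CH and smooth bumps in ZFC}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The continuum hypothesis yields a nonseparable space $C(K)$ and a nonseparable
Asplund space with no support set, while ZFC proves that every Asplund space has
a Lipschitz $C^1$ bump function and $C^1$ partitions of unity.
\end{abstract}

\section{Preface}

Banach spaces are real, $B^*$ is the closed unit ball of $X^*$, and $C^1$ means
continuously Fr\'echet differentiable. A Banach space $X$ is {\em Asplund} if its
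separable subspaces have separable duals. In that case (\cite{NP},
\cite[\S I.5]{DGZ})
\begin{equation}\label{frag}
\begin{minipage}[c]{115mm}
every nonempty bounded subset of $X^*$ has nonempty relatively weak$^*$ open
subsets of arbitrarily small norm diameter.
\end{minipage}
\end{equation}
A {\em support set} is a nonempty closed convex $D\subseteq X$ such that for each
$y\in D$ some $\varphi\in X^*$ satisfies
$\varphi(y)=\inf_D\varphi<\sup_D\varphi$. A {\em bump} is a real function on $X$
with bounded nonempty support. We say that $X$ has {\em $C^1$ partitions of unity}
if every open cover has a subordinate locally finite partition of unity made of
$C^1$ functions.

Rolewicz \cite{Ro} showed that separable spaces have no support sets, and asked
whether nonseparable spaces always have them. They do under Martin's Maximum
(Todorcevic \cite{To}). Consistent counterexamples were given by Koszmider
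\cite{Ko} and Todorcevic \cite{To}; see also \cite{LT}. Kunen's CH space
\cite{Ne} has no uncountable biorthogonal system, but it does have a support set.
D\v zamonja and Juh\'asz \cite{DJ} took up the question whether CH gives a
counterexample, and obtained a partial result.

A space with a Fr\'echet differentiable bump is Asplund (\cite{EL},
\cite[\S II.5]{DGZ}). Whether the converse holds is a long-standing problem, and
so is the question whether such a bump yields $C^1$ partitions of unity (see
\cite{DGZ,HJ}). The partitions are known to exist when $X^*$ is separable, when
$X$ is reflexive \cite{Tor}, and more generally when $X^*$ has a locally uniformly
rotund dual norm \cite{Ha08}. Haydon found Asplund spaces with no G\^ateaux smooth
equivalent norm \cite{Ha90}, but his spaces, which come from trees, have smooth
bumps \cite{Ha99}.

Does CH give a counterexample to Rolewicz's problem? Can a construction of that
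kind give an Asplund space with no smooth bump? To our knowledge neither question
has been answered.

\begin{theorem}
(1) CH implies that there is a compact space $K$ such that $C(K)$ is nonseparable
and has no support set. Moreover, $C(K)$ has a nonseparable Asplund quotient, which
has no support set either.
(2) In ZFC, every Asplund space has a Lipschitz $C^1$ bump and $C^1$ partitions
of unity.
\end{theorem}

Thus four properties of a Banach space are equivalent: being Asplund, having a
Fr\'echet differentiable bump, having a Lipschitz $C^1$ bump, and having $C^1$
partitions of unity. We make no claim about higher orders of smoothness.

Part (1) uses the idea by which Abraham and Shelah \cite{AS} obtain an inseparable
sequence with no Lusin subsequence. All countable pieces of a possible
counterexample are listed in advance. Each new term of an almost disjoint sequence
is built from finite conditions, so that for every listed piece either a good event
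occurs or a finite witness shows that the piece does not reflect the new term.
The use of a split Cantor set comes from \cite{Ko,DJ}, and the treatment of tuples
one coordinate at a time comes from Kunen's example.

Part (2) shows that this method cannot remove smooth bumps. Its proof is independent
of (1), and shares with \cite{AS} only a finiteness condition of Lusin's form,
(\ref{lusin}) below. Making a supremum locally finite by adding small terms that
vanish at infinity is a device of Talagrand \cite{Ta} and Haydon \cite{Ha96}. In a
general Asplund space the natural added terms are not smooth. The new step is to
build them from the very functions that are being constructed, and to resolve this
circle by a contraction.

\section{Proofs}

\subsection{CH gives a space with no support set}

In this subsection CH is assumed. A {\em cylinder} is a set
$[s]=\{r\in2^\omega\mid s\subset r\}$ with $s\in2^{<\omega}$. For $r\in 2^\omega$
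let $B_n(r)$ be the cylinder of all points whose first difference from $r$ is at $n$.
We shall define distinct points $r_\alpha\in2^\omega$ and sets
$A_\alpha\subseteq\alpha$, for $\alpha<\omega_1$, with two properties. The first is
this.
\begin{equation}\label{A1}
\begin{minipage}[c]{115mm}
Each $B_n(r_\alpha)$ contains $r_\gamma$ for at most one $\gamma\in A_\alpha$. Call
$n$ {\em free} for $\alpha$ if there is no such $\gamma$. Infinitely many even
numbers and infinitely many odd numbers are free for $\alpha$.
\end{minipage}
\end{equation}
In particular the sets $A_\alpha$ are almost disjoint. Define
$\sigma_\alpha:2^\omega\times\{-1,1\}\to\{-1,1\}$ by recursion:
\[
\sigma_\alpha(r,e)=
\begin{cases}
e & \text{if } r=r_\alpha,\\
-\sigma_\gamma(r,e) & \text{if } r,r_\gamma\in B_n(r_\alpha)\text{ and }\gamma\in A_\alpha,\\
(-1)^n & \text{if } r\in B_n(r_\alpha)\text{ and $n$ is free for }\alpha.
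\end{cases}
\]
Induction on $\alpha$ gives the following.
\begin{equation}\label{local}
\begin{minipage}[c]{115mm}
Every $r$ lies in a cylinder $J$ such that, on $J\times\{-1,1\}$, either
$\sigma_\alpha$ is constant, or $\sigma_\alpha=\pm\sigma_\gamma$ where
$\gamma\le\alpha$ and $r=r_\gamma$.
\end{minipage}
\end{equation}
So for $\alpha<\beta$ the value $\sigma_\alpha(r_\beta,e)$ does not depend on $e$,
and we denote it by $\sigma_\alpha(r_\beta)$. Write $\alpha\prec_e\beta$ if
$\alpha\in A_\beta$ and $\sigma_\alpha(r_\beta)=e$.

A {\em block sequence} is a sequence $\langle a^\xi\mid\xi<\omega_1\rangle$ of
increasing $k$-tuples of countable ordinals such that every entry of $a^\xi$ is
below every entry of $a^\eta$ whenever $\xi<\eta$. The second property is this.
\begin{equation}\label{A2}
\begin{minipage}[c]{115mm}
For every block sequence of $k$-tuples and every $e\in\{-1,1\}$ there are
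$\xi<\eta$ such that $a^\xi_i\prec_e a^\eta_i$ for all $i<k$.
\end{minipage}
\end{equation}
We first deduce part (1) of the theorem from these properties.

Let $K\subseteq2^\omega\times\{-1,1\}^{\omega_1}$ be the range of the map
$(r,e)\mapsto(r,\langle\sigma_\alpha(r,e)\mid\alpha<\omega_1\rangle)$. Let
$\pi:K\to2^\omega$ be the projection, and regard the $\sigma_\alpha$ as coordinate
functions on $K$. Over $r_\gamma$ there are two points $x_\gamma^+,x_\gamma^-$, with
$\sigma_\gamma(x_\gamma^\pm)=\pm1$. Every other fibre is a single point.

By (\ref{local}), the sets $\pi^{-1}(J)\cap\{\sigma_\gamma=\pm1\}$, for cylinders
$J\ni r_\gamma$, form a neighbourhood base at $x_\gamma^\pm$. At the other points
the sets $\pi^{-1}(J)$ form a base. Hence every ultrafilter on $K$ converges: take
the limit $r$ of $\pi$ and, if $r=r_\gamma$, the limit of $\sigma_\gamma$. So $K$ is
compact.

\begin{claim}\label{approx}
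Each $f\in C(K)$ is constant on all but countably many fibres. Given also a signed
Radon measure $\mu$ and $\delta>0$, there are a partition of $2^\omega$ into finitely
many cylinders $I_j$ and $J_i$, ordinals $a_i$ with $r_{a_i}\in J_i$, and rationals
$w_j,u_i,v_i$ such that
\begin{gather*}
|f-w_j|<\delta\ \text{ on }\pi^{-1}(I_j),\qquad
|f-u_i-v_i\sigma_{a_i}|<\delta\ \text{ on }\pi^{-1}(J_i),\\
\sum_i|\mu|\bigl(\pi^{-1}(J_i\setminus\{r_{a_i}\})\bigr)<\delta .
\end{gather*}
\end{claim}
{\bf Proof.}
If $f$ is constant on the fibre over $r$, then over every small enough cylinder
around $r$ it is within $\delta$ of a rational constant. Otherwise $r=r_\gamma$, and
over every small enough cylinder around $r$ it is within $\delta$ of some
$u+v\sigma_\gamma$ with $u,v$ rational. Finitely many of these cylinders cover
$2^\omega$. It follows that $|f(x_\beta^+)-f(x_\beta^-)|<2\delta$ for all large
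$\beta$. As $\delta$ is arbitrary, the first assertion holds.

So cylinders of the second kind are needed at only countably many points $r$. Choose
them so small that the numbers $|\mu|(\pi^{-1}(J\setminus\{r\}))$ have sum less than
$\delta$. Take a finite subcover and keep its maximal members. These are pairwise
disjoint.\qed

\begin{claim}
$C(K)$ has no support set.
\end{claim}
{\bf Proof.}
Suppose that $D$ is a support set. We may assume that $0\in D$. Following Borwein and
Vanderwerff \cite{BV}, we find $f_\xi\in D$ and measures $\mu_\xi$, for
$0<\xi<\omega_1$, such that
\begin{equation}\label{semi}
\mu_\xi(f_\xi)=1,\qquad\text{and}\qquad
\mu_\eta(f_\xi)=0,\quad\mu_\xi(f_\eta)\ge0\quad\text{for }\xi<\eta .
\end{equation}
Put $f_0=0$. At stage $\eta$ take a convergent convex series
$y=\sum_{\xi<\eta}\lambda_\xi f_\xi$ with all $\lambda_\xi>0$. Then $y\in D$. Let
$\mu_\eta$ satisfy $\mu_\eta(y)=\inf_D\mu_\eta<\sup_D\mu_\eta$. The infimum is
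attained at every $f_\xi$ with $\xi<\eta$, so it is $0$. Choose $f_\eta\in D$ with
$\mu_\eta(f_\eta)>0$, and rescale $\mu_\eta$.

We now pass to uncountable subsequences several times. First arrange that
$\|f_\xi\|,\|\mu_\xi\|\le N$ for all $\xi$, and fix $\delta>0$ with
$\theta=(2N+2)\delta<1/4$. Apply Claim \ref{approx} to each pair $f_\xi,\mu_\xi$. We
may assume that the cylinders and the rationals do not depend on $\xi$. By the
$\Delta$-system lemma we may assume that the ordinals attached to some of the
cylinders $J_i$ do not depend on $\xi$, while those attached to the others, say
$J_0,\dots,J_{k-1}$, form a block sequence $\langle a^\xi\rangle$.

Put $F=K\setminus\bigcup_{i<k}\pi^{-1}(J_i)$. There is one function $h\in C(F)$ with
$|f_\xi-h|<\delta$ on $F$ for all $\xi$. Let $p_i^\xi$ and $q_i^\xi$ be the masses
that $\mu_\xi$ gives to $x^+_{a_i^\xi}$ and $x^-_{a_i^\xi}$, and put
\begin{gather*}
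b_\xi=\int_Fh\,d\mu_\xi+\sum_{i<k}(p_i^\xi+q_i^\xi)u_i,\\
t_\xi=\sum_{i<k}(p_i^\xi+q_i^\xi)v_i,\qquad
d_\xi=\sum_{i<k}(p_i^\xi-q_i^\xi)v_i .
\end{gather*}
We may assume that these are within $\delta$ of fixed numbers $b,t,d$. For any two
indices $\xi,\eta$, in either order, Claim \ref{approx} gives
\[
\Bigl|\mu_\xi(f_\eta)-b_\xi-\sum_{i<k}v_i\bigl(p_i^\xi\,\sigma_{a_i^\eta}(x^+_{a_i^\xi})
+q_i^\xi\,\sigma_{a_i^\eta}(x^-_{a_i^\xi})\bigr)\Bigr|\le2N\delta .
\]
We use this estimate in three ways.
\begin{enumerate}
\item Taking $\xi=\eta$, we get $b+d\ge1-\theta$.
\item Let $e=\pm1$, and let $\xi<\eta$ be given by (\ref{A2}). Then
$\sigma_{a_i^\xi}$ equals $e$ at both points over $r_{a_i^\eta}$. Since
$\mu_\eta(f_\xi)=0$, we get $|b+et|\le\theta$. This holds for both signs, so
$|b|\le\theta$.
\item For such a pair we have $a_i^\xi\in A_{a_i^\eta}$, and so
$\sigma_{a_i^\eta}(x^\pm_{a_i^\xi})=\mp1$. Hence $\mu_\xi(f_\eta)\le b-d+\theta$.
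\end{enumerate}
Together these give $\mu_\xi(f_\eta)\le2b-(b+d)+\theta\le4\theta-1<0$, contrary to
(\ref{semi}).\qed

Let $X$ be the quotient of $C(K)$ by $\{g\circ\pi\mid g\in C(2^\omega)\}$. It has no
support set, because the preimage of one would be a support set in $C(K)$. For
$\alpha<\beta$ the values of $\sigma_\beta-\sigma_\alpha$ at $x_\beta^+$ and
$x_\beta^-$ differ by $2$. So $X$ is nonseparable, and hence so is $C(K)$.

The dual $X^*$ consists of the measures $\mu$ whose image under $\pi$ is zero. Since
the fibres are finite, the nonatomic part $\mu'$ of such a measure also has image
zero. Claim \ref{approx} then gives $|\mu'(f)|\le\delta(\|\mu'\|+\|f\|)$ for all $f$
and $\delta$, so $\mu'=0$. Thus $\mu$ is an absolutely convergent combination of the
functionals $f\mapsto f(x_\alpha^+)-f(x_\alpha^-)$. All but countably many of these
vanish on any given separable subspace. Therefore $X$ is Asplund.

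\medskip
It remains to obtain (\ref{A1}) and (\ref{A2}). By CH let
$\langle E_\nu\mid\nu<\omega_1\rangle$ list all countable sets of finite tuples of
countable ordinals. Suppose that $r_\alpha$ and $A_\alpha$ are defined for
$\alpha<\beta$. A {\em task at $\beta$} is a pair $(S,e)$, where $e=\pm1$ and
\[
S=\{a_i\mid a\in E_\nu,\ \ r_{a_j}\in J_j\text{ for all }j<k,\ \
a_j\prec_e\beta_j\text{ for all }j<i\}.
\]
Here $\nu<\beta$, $E_\nu\subseteq\beta^k$, $i<k$, the $J_j$ are cylinders, and
$\beta_0,\dots,\beta_{i-1}<\beta$. There are countably many tasks at $\beta$. For each
of them we require one of two possibilities:
\begin{enumerate}
\item[(a)] $\gamma\prec_e\beta$ for some $\gamma\in S$;
\item[(b)] $r_\beta$ is not in the closure of $\{r_\gamma\mid\gamma\in S\}$.
\end{enumerate}

This requirement implies (\ref{A2}). Given a block sequence, choose $\zeta<\omega_1$
such that the points $(r_{a^\xi_j})_{j<k}$ with $\xi<\zeta$ are dense, in the topology
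of $(2^\omega)^k$, among all such points. Let $E_\nu=\{a^\xi\mid\xi<\zeta\}$. Take
$\eta\ge\zeta$ such that all entries of $a^\eta=(\beta_0,\dots,\beta_{k-1})$ exceed
$\nu$. We prove the following by induction on $i\le k$:
\begin{quote}
for all cylinders $J_j\ni r_{\beta_j}$ $(j<k)$ there is $a\in E_\nu$ such that
$r_{a_j}\in J_j$ for all $j<k$ and $a_j\prec_e\beta_j$ for all $j<i$.
\end{quote}
For $i=0$ this is the choice of $\zeta$. Assume it for some $i<k$, and fix the
cylinders. They determine a task $(S,e)$ at $\beta_i$. The inductive hypothesis,
applied with smaller and smaller $J_i$, rules out (b). So (a) holds, and this is the
statement for $i+1$. The case $i=k$ gives (\ref{A2}).

To define $r_\beta$ and $A_\beta$ we use finite conditions. A condition is a pair
$(s,A)$ such that:
\begin{enumerate}
\item $s\in2^{<\omega}$, and $A\subseteq\beta$ is finite;
\item the points $r_\gamma$, $\gamma\in A$, are outside $[s]$, and their first
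differences from $s$ are at distinct places.
\end{enumerate}
A condition $(s',A')$ extends $(s,A)$ if $s\subseteq s'$, $A\subseteq A'$, and
$r_\gamma\in[s]$ for all $\gamma\in A'\setminus A$. We take a sequence of successive
extensions that meets countably many dense sets, and let $r_\beta$ and $A_\beta$ be the
unions of its two coordinates.

By lengthening $s$ alone we can make $r_\gamma\notin[s]$ for any given $\gamma<\beta$.
In the same way we can obtain two consecutive places, as late as we wish, at which no
$r_\gamma$ with $\gamma\in A$ first differs from $s$. These places stay free in all
extensions. The corresponding dense sets ensure that $r_\beta$ is new and that
(\ref{A1}) holds.

Fix a task $(S,e)$. Say that $(s,A)$ has {\em type (a)} if $\sigma_\gamma$ is
constantly $e$ over $[s]$ for some $\gamma\in A\cap S$. Say that it has {\em type (b)}
if $r_\gamma\notin[s]$ for all $\gamma\in S$. A condition of either type secures the
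corresponding possibility, so the next claim completes the construction.

\begin{claim}
The conditions of type (a) or (b) are dense.
\end{claim}
{\bf Proof.}
If $(s,A)$ does not have type (b), pick $\gamma\in S$ with $r_\gamma\in[s]$. Choose
$n\ge|s|$ that is free for $\gamma$ and satisfies $(-1)^n=e$. Let
$[s']=B_n(r_\gamma)$. Then $(s',A\cup\{\gamma\})$ is an extension of type (a).\qed

\subsection{ZFC: Asplund $\Rightarrow$ $C^1$ bumps and partitions of unity}

Let $X$ be an Asplund space, and let $\calK$ be the family of nonempty weak$^*$
compact subsets of $B^*$. For $C\in\calK$ put
\[ s_C(x)=\max\{\varphi(x)\mid\varphi\in C\}. \]
This function is $1$-Lipschitz. Part (2) of the theorem follows from the next lemma.

\begin{lemma}\label{main}
For every $C\in\calK$ and $0<\eta\le1$ there is a $2$-Lipschitz $C^1$ function
$g:X\to\R$ with $|g-s_C|\le\eta$.
\end{lemma}

For the bump, take $C=B^*$ and $\eta=1/4$, so that $s_C$ is the norm. Compose $g$ with
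a smooth function that equals $1$ on $(-\infty,1/4]$ and $0$ on $[1/2,\infty)$. The
result is Lipschitz and $C^1$, equals $1$ at the origin, and vanishes outside the unit
ball.

For the partitions of unity, call a set {\em good} if it has the form $\{f>0\}$ with
$f\ge0$ of class $C^1$. Finite intersections of good sets are good. For a closed
subspace $Y$ let $d_Y$ be the distance to $Y$. Then $d_Y=s_C$ with
$C=B^*\cap Y^\perp$. So if $d$ is some $d_Y$ or a translate of the norm, and $a<b$,
the lemma gives a good set between $\{d\le a\}$ and $\{d<b\}$, and another between
$\{d\ge b\}$ and $\{d>a\}$.

\begin{claim}
For every closed subspace $Y$ and $\varepsilon>0$, the set $\{d_Y<\varepsilon\}$ is
covered by a $\sigma$-discrete family $\calU(Y,\varepsilon)$ of good sets of diameter
at most $4\varepsilon$.
\end{claim}
{\bf Proof.}
We use induction on the density of $Y$. If $Y$ is separable, then for each $y$ in a
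countable dense subset of $Y$ take a good set between the balls of radii $\varepsilon$
and $2\varepsilon$ around $y$.

Otherwise let $\{y_\xi\mid\xi<\kappa\}$ be a dense subset of least cardinality
$\kappa$. For $\alpha<\kappa$ let $Y_\alpha$ be the closed span of
$\{y_\xi\mid\xi<\alpha\}$, and write $d_\alpha=d_{Y_\alpha}$. For $\gamma<\kappa$ and
$m\ge1$ choose a good set $W_{\gamma,m}$ with
\[
\{d_\gamma\ge\varepsilon,\ d_{\gamma+1}\le\varepsilon-\tfrac3m\}
\subseteq W_{\gamma,m}\subseteq
\{d_\gamma>\varepsilon-\tfrac1m,\ d_{\gamma+1}<\varepsilon-\tfrac2m\}.
\]
If $\gamma<\gamma'$ then $d_{\gamma+1}\ge d_{\gamma'}$, so $W_{\gamma,m}$ and
$W_{\gamma',m}$ are at distance at least $1/m$. Hence the family
\[
\calU(Y_0,\varepsilon)\cup\{W_{\gamma,m}\cap U\mid\gamma<\kappa,\ m\ge1,\
U\in\calU(Y_{\gamma+1},\varepsilon)\}
\]
is $\sigma$-discrete. If $d_Y(x)<\varepsilon$, the least $\alpha$ with
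$d_\alpha(x)<\varepsilon$ is either $0$ or a successor $\gamma+1$. In the second case
$x\in W_{\gamma,m}$ for large $m$. In both cases the family covers $x$.\qed

Thus $\bigcup_{k\ge1}\calU(X,1/k)$ is a $\sigma$-discrete base of good sets, and a
standard argument applies (see \cite{Tor}). Given an open cover, list the basic sets
whose closures lie in a member of the cover as $\{f_{n,j}>0\}$, so that the family is
discrete for each $n$. Put $f_n=\sum_jf_{n,j}$. Take a smooth $\chi:\R\to[0,1]$ with
$\chi(0)=1$ and $\chi=0$ on $[1,\infty)$, and consider the functions
\[ f_{n,j}\prod_{m<n}\chi(nf_m). \]
Given $x$, let $m$ be least with $f_m(x)>0$. One of the functions with $n=m$ is positive
at $x$, and all those with $n$ large vanish on a common neighbourhood of $x$. So the
family is locally finite and has a positive sum. Dividing by the sum gives the
partition of unity.

\medskip\noindent
{\bf Proof of Lemma \ref{main}.}
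We construct all the approximations at once. A {\em system} is a family
\[ g=\langle g_{C,\eta}\mid C\in\calK,\ 0<\eta\le1\rangle \]
of $2$-Lipschitz functions with $|g_{C,\eta}-s_C|\le\eta$. The functions $s_C$
themselves form a system. The set of systems is a complete metric space under
\[ d(g,g')=\sup_{C,\eta,x}|g_{C,\eta}(x)-g'_{C,\eta}(x)|. \]
We shall define a contraction $T$ of this space and show that its fixed point consists
of $C^1$ functions.

For each $C\in\calK$ fix the following decomposition. Put $C_0=C$. If
$C_\beta\ne\emptyset$, use (\ref{frag}) to choose a nonempty relatively weak$^*$ open
$U_\beta\subseteq C_\beta$ of diameter at most $1/8$, and put
$C_{\beta+1}=C_\beta\setminus U_\beta$. Take intersections at limit stages. By
compactness there is a last $\tau$ with $C_\tau\ne\emptyset$.

For $\beta\le\tau$ let $D_\beta\subseteq C_\beta$ be the weak$^*$ closure of $U_\beta$,
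pick $\varphi_\beta\in U_\beta$, and put $E_\beta=8(D_\beta-\varphi_\beta)$. Then
$E_\beta\in\calK$ and
\[ s_{D_\beta}=\varphi_\beta+\tfrac18s_{E_\beta}\le s_C . \]
Define the {\em gaps} by $\Gamma_\beta=s_{C_\beta}-s_{C_{\beta+1}}$ for $\beta<\tau$,
and $\Gamma_\tau=+\infty$. The numbers $s_{C_\beta}(x)$ are nonincreasing in $\beta$ and
lie in $[-\|x\|,\|x\|]$. Hence for every $x$ and $\delta>0$
\begin{equation}\label{lusin}
\{\beta\le\tau\mid\Gamma_\beta(x)>\delta\}\ \text{ is finite.}
\end{equation}
Also, for every $x$,
\begin{equation}\label{top}
\text{some $\beta\le\tau$ satisfies }\ s_{D_\beta}(x)=s_C(x)\ \text{ and }\
\Gamma_\beta(x)>0 .
\end{equation}
Indeed, the set $M=\{\varphi\in C\mid\varphi(x)=s_C(x)\}$ is weak$^*$ compact and
nonempty. So the first $C_\gamma$ that misses $M$ has a successor index
$\gamma=\beta+1$, and this $\beta$ works.

Fix a smooth $\psi:\R\to[0,1]$ with $\psi=0$ on $(-\infty,3]$, $\psi=1$ on
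$[40,\infty)$, and $|\psi'|\le1/32$. Let a system $g$ and a pair $C,\eta$ be given. Put
$\delta_n=2^{-n}\eta/4$. For $\beta\le\tau$ and $n<\omega$ define
\begin{equation}\label{h}
h_{\beta,n}=\varphi_\beta+\tfrac18\,g_{E_\beta,\delta_n}-\delta_n
+4\delta_n\,\psi\Bigl(\frac{g_{C_\beta,\delta_n}-g_{C_{\beta+1},\delta_n}}{\delta_n}\Bigr),
\end{equation}
where the factor $\psi(\cdots)$ is read as $1$ when $\beta=\tau$. The Lipschitz constant
of $h_{\beta,n}$ is at most $1+\frac14+\frac12<2$. Since $g$ is a system, we have the
following estimates.
\begin{enumerate}
\item[(i)] $h_{\beta,n}\le s_C+4\delta_n$ everywhere.
\item[(ii)] If $\Gamma_\beta(x)\le\delta_n$, then the factor $\psi(\cdots)$ is $0$ at
$x$, and so $h_{\beta,n}(x)\le s_C(x)$.
\item[(iii)] If $\beta$ is as in (\ref{top}) and $42\delta_n\le\Gamma_\beta(x)$, then
the factor is $1$ at $x$, and so $h_{\beta,n}(x)\ge s_C(x)+2\delta_n$.
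\end{enumerate}
For $i=(\beta,n)$ write $h_i=h_{\beta,n}$ and $\delta_i=\delta_n$. By (i), (ii) and
(\ref{lusin}), for each $x$ and $\lambda>0$ the set
\[ F(x,\lambda)=\{i\mid h_i(x)>s_C(x)+\lambda\} \]
is finite. With $t^+=\max(t,0)$, consider the equation
\begin{equation}\label{eq}
\sum_i\Bigl(\frac{(h_i(x)-u)^+}{\delta_i}\Bigr)^2=1,\qquad u>s_C(x).
\end{equation}
On each half-line $u\ge s_C(x)+\lambda$ the left side is a finite sum. So it is
continuous in $u$, and strictly decreasing as long as it is positive. It is at least $1$
at $u=s_C(x)+\delta_n$ for $n$ as in (iii), and it is $0$ at $u=s_C(x)+\eta$ by (i).
Hence (\ref{eq}) has exactly one solution $u=G(x)$, and $s_C<G\le s_C+\eta$. We set
$(Tg)_{C,\eta}=G$.

For a finite nonempty set $F$ of indices and $t\in\R^F$, let $\Phi_F(t)$ be the unique
real $u$ with $\sum_{i\in F}((t_i-u)^+/\delta_i)^2=1$. By the implicit function theorem
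$\Phi_F$ is $C^1$, and
\[
\partial_i\Phi_F(t)=\frac{(t_i-u)^+\,\delta_i^{-2}}{\sum_{j\in F}(t_j-u)^+\,\delta_j^{-2}} .
\]
These derivatives are nonnegative and have sum $1$. In particular $\Phi_F$ is
$1$-Lipschitz for the maximum norm.

\begin{claim}\label{finite}
For every $x$ there is a finite $F$ such that $G=\Phi_F((h_i)_{i\in F})$ on a
neighbourhood of $x$. Moreover, $Tg$ is a system, and $d(Tg,Tg')\le\frac38\,d(g,g')$.
\end{claim}
{\bf Proof.}
Let $\lambda=(G(x)-s_C(x))/2$, and let $F$ be any finite set containing $F(x,\lambda)$.
Put $H=\Phi_F((h_i)_{i\in F})$. The terms of (\ref{eq}) with $i\notin F$ vanish at
$u=G(x)$, so $H(x)=G(x)=s_C(x)+2\lambda$. The functions $H$, $s_C$ and $h_i$ are all
$2$-Lipschitz. So if $\|y-x\|<\lambda/4$, then
\[
H(y)>s_C(x)+\tfrac32\lambda>s_C(y),\qquad
h_i(y)<s_C(x)+\tfrac32\lambda\quad\text{for all }i\notin F .
\]
Thus $H(y)$ solves (\ref{eq}) at $y$, and $G(y)=H(y)$. It follows that $G$ is locally
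$2$-Lipschitz, hence $2$-Lipschitz. So $Tg$ is a system.

Let $h'_i$ and $G'$ be defined from a second system $g'$. By (\ref{h}),
\[
|h_i-h_i'|\le\bigl(\tfrac18+4\cdot\tfrac1{32}\cdot2\bigr)\,d(g,g')=\tfrac38\,d(g,g').
\]
At any given $x$ one finite set $F$ serves for both systems. Therefore
$|G(x)-G'(x)|\le\frac38\,d(g,g')$.\qed

By the contraction principle there is a system $g$ with $Tg=g$. To prove that its
members are $C^1$, define, for a Lipschitz function $f$ and a point $x$,
\[ \rho(f,x)=\inf_{\varphi\in X^*}\ \inf_{r>0}\ \Lip\bigl(f-\varphi;\,B(x,r)\bigr), \]
where $\Lip(\,\cdot\,;B(x,r))$ is the Lipschitz constant on the open ball. For fixed $x$
this is a seminorm in $f$. It is at most $\Lip f$, and it vanishes on continuous affine
functions.

Suppose that $f_1,\dots,f_m$ are Lipschitz, $\Phi$ is $C^1$ on $\R^m$, and
$c_j=\partial_j\Phi(f_1(x),\dots,f_m(x))$. Then the Lipschitz constant of
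$\Phi(f_1,\dots,f_m)-\sum_jc_jf_j$ on $B(x,r)$ tends to $0$ with $r$. Hence
\begin{equation}\label{chain}
\rho\bigl(\Phi(f_1,\dots,f_m),x\bigr)\le\sum_j|c_j|\,\rho(f_j,x).
\end{equation}

Let $\rho^*$ be the supremum of $\rho(g_{C,\eta},x)$ over all $C$, $\eta$ and $x$. Then
$\rho^*\le2$. By (\ref{h}) and (\ref{chain}), all the functions $h_i$ defined from $g$
satisfy $\rho(h_i,x)\le\frac38\rho^*$. By Claim \ref{finite} and (\ref{chain}), so do all
the functions $(Tg)_{C,\eta}$. Since $Tg=g$, we obtain $\rho^*\le\frac38\rho^*$. Thus
$\rho^*=0$.

Finally, let $f=g_{C,\eta}$ and $x\in X$. Choose $\xi_n\in X^*$ and $r_n>0$ with
$\Lip(f-\xi_n;B(x,r_n))\le1/n$. Then $\|\xi_n-\xi_m\|\le1/n+1/m$, so the $\xi_n$ converge
in norm to some $\xi$, and $\Lip(f-\xi;B(x,r))\to0$ as $r\to0$. Hence $f$ is Fr\'echet
differentiable at $x$, with $f'(x)=\xi$. This holds at every point, and for
$y\in B(x,r)$ we have
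\[ \|f'(y)-f'(x)\|\le\Lip\bigl(f-\xi;B(x,r)\bigr). \]
So $f'$ is continuous. This proves the lemma, and with it the theorem.\qed

\begin{thebibliography}{99}
\bibitem{AS} U. Abraham and S. Shelah, Lusin sequences under CH and under Martin's
Axiom, {\em Fund. Math.} 169 (2001).
\bibitem{BV} J. M. Borwein and J. D. Vanderwerff, Banach spaces that admit support sets,
{\em Proc. Amer. Math. Soc.} 124 (1996).
\bibitem{DGZ} R. Deville, G. Godefroy and V. Zizler, {\em Smoothness and Renormings in
Banach Spaces}, Longman, 1993.
\bibitem{DJ} M. D\v zamonja and I. Juh\'asz, CH, a problem of Rolewicz and bidiscrete
systems, {\em Topology Appl.} 158 (2011).
\bibitem{EL} I. Ekeland and G. Lebourg, Generic Fr\'echet-differentiability and perturbed
optimization problems in Banach spaces, {\em Trans. Amer. Math. Soc.} 224 (1976).
\bibitem{HJ} P. H\'ajek and M. Johanis, {\em Smooth Analysis in Banach Spaces},
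De Gruyter, 2014.
\bibitem{Ha90} R. Haydon, A counterexample to several questions about scattered compact
spaces, {\em Bull. London Math. Soc.} 22 (1990).
\bibitem{Ha96} R. Haydon, Smooth functions and partitions of unity on certain Banach
spaces, {\em Quart. J. Math. Oxford} 47 (1996).
\bibitem{Ha99} R. Haydon, Trees in renorming theory, {\em Proc. London Math. Soc.} 78
(1999).
\bibitem{Ha08} R. Haydon, Locally uniformly convex norms in Banach spaces and their
duals, {\em J. Funct. Anal.} 254 (2008).
\bibitem{Ko} P. Koszmider, On a problem of Rolewicz about Banach spaces that admit
support sets, {\em J. Funct. Anal.} 257 (2009).
\bibitem{LT} J. Lopez-Abad and S. Todorcevic, Generic Banach spaces and generic
simplexes, {\em J. Funct. Anal.} 261 (2011).
\bibitem{NP} I. Namioka and R. R. Phelps, Banach spaces which are Asplund spaces,
{\em Duke Math. J.} 42 (1975).
\bibitem{Ne} S. Negrepontis, Banach spaces and topology, in {\em Handbook of
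Set-Theoretic Topology}, North-Holland, 1984.
\bibitem{Ro} S. Rolewicz, On convex sets containing only points of support,
{\em Comment. Math.}, Special Issue 1 (1978).
\bibitem{Ta} M. Talagrand, Renormages de quelques $C(K)$, {\em Israel J. Math.} 54
(1986).
\bibitem{To} S. Todorcevic, Biorthogonal systems and quotient spaces via Baire category
methods, {\em Math. Ann.} 335 (2006).
\bibitem{Tor} H. Toru\'nczyk, Smooth partitions of unity on some non-separable Banach
spaces, {\em Studia Math.} 46 (1973).
\end{thebibliography}

\end{document}
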